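# Inverse scattering and soliton resolution for the Benjamin–Ono equation on all of $L^2(\mathbb R)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Fokas–Ablowitz scattering transform of the Benjamin–Ono equation, with one constant phase renormalized, is a homeomorphism from real $L^2(\mathbb R)$ onto an explicit space of scattering data. We then prove soliton resolution in norm for every $L^2$ solution, with no smallness or decay assumption. The radiation is in general not free: it carries the phase $\exp(i\int_0^xu_0)$.

## 1. Introduction

We study real solutions of
$$u_t=\partial_x(|D|u-u^2),\qquad D=-i\partial_x .\tag{BO}$$
Write $\hat f(\xi)=\int e^{-ix\xi}f\,dx$, $\langle f,g\rangle=\int f\bar g$, and $\|\cdot\|$ for the $L^2$ norm. Let $\Pi$ be the projection onto $L^2_+=\{f:\operatorname{supp}\hat f\subset[0,\infty)\}$, and let $\Pi_-=1-\Pi$. For $u\in L^2_r:=L^2(\mathbb R;\mathbb R)$, the Lax operator is
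$$L_uf=Df-\Pi(uf),\qquad f\in H^1_+=H^1\cap L^2_+ .$$

### Previous results

*The inverse problem.* Fokas and Ablowitz [FA] found a formal inverse scattering transform for (BO). Coifman and Wickerhauser [CW] justified a version of it for small, decaying data. Wu [W1, W2] solved the direct problem for large decaying data and left the inverse problem open.

Sun [S] solved the inverse problem for finite multisolitons. Pan and Tian [PT2] realized every admissible infinite family of soliton parameters by a reflectionless potential. On the torus, Gérard and Kappeler [GK] constructed global Birkhoff coordinates. On the line, I know of no uniqueness theorem or description of the range for large data with radiation.

*Long-time behaviour.* Using Gérard's explicit formula [G], Gassot, Gérard and Miller [GGM] proved soliton resolution when $u_0,xu_0\in H^1$ and $x^2u_0\in\mathbb R+L^2$. Gassot and Gérard [GG] treated infinite multisolitons. Pan and Tian obtained resolution with free radiation in $H^s$, $s>-\frac12$, when $\langle x\rangle^{\frac12+\varepsilon}u_0\in H^s$ [PT1] or $u_0\in H^s\cap L^1$ [PT2].

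For general $L^2$ data, the best result is that of Badreddine, Killip and Vişan [BKV]. It gives convergence to a soliton or to zero on moving windows of fixed width, and does not describe the radiation.

### The scattering data

Let $u\in L^2_r$ and $L=L_u$. The following definitions are justified in Section 3.

Let $\lambda_1<\lambda_2<\dots$ be the negative eigenvalues of $L$. There are $N\in\{0,1,\dots,\infty\}$ of them, and we put $\lambda_j=0$ for $j>N$. Let $a_j$ be the projection of $\Pi u$ onto the $j$-th eigenspace, and let $r_j\perp a_j$ solve $(L-\lambda_j)r_j=\Pi u-a_j$. There is a unique $\gamma_j\in\mathbb R$ such that
$$(x-\zeta_j)a_j=i(1+r_j),\qquad \zeta_j=\gamma_j+\frac{i}{2\lambda_j}.\tag{1.1}$$
The number $-\zeta_j$ is the phase constant of [FA, W2].

For a real primitive $\Theta$ of $u$, set
$$E=e^{i\Theta},\qquad Wg=\lim_{y\to+\infty}e^{iyL}\,\Pi E\,e^{-iyD}g\quad(g\in L^2_+),\qquad w=W^*\Pi u,\qquad\beta=\hat w.\tag{1.2}$$
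Replacing $\Theta$ by $\Theta-c$ multiplies $\beta$ by $e^{ic}$. We define
$$\mathcal S(u)=\big((\lambda_j),(\gamma_j),\beta\big)\qquad\text{using }\ \Theta(x)=\int_0^xu .$$
For $u\in C_c^\infty$, this $\beta$ is the reflection coefficient of [FA, W2] multiplied by the constant $-i\exp(-i\int_0^\infty u)$.

Let $\mathcal D$ be the set of all triples with
$$\lambda_1<\lambda_2<\dots<0,\qquad \sum|\lambda_j|<\infty,\qquad \gamma_j\in\mathbb R,\qquad \beta\in L^2(0,\infty),$$
where $N\le\infty$ is arbitrary. We give it the metric $\sum_j|\lambda_je^{i\arctan\gamma_j}-\lambda_j'e^{i\arctan\gamma'_j}|+\|\beta-\beta'\|$. Convergence therefore means that $(\lambda_j)$ converges in $\ell^1$, that $\gamma_j$ converges whenever the limiting $\lambda_j$ is nonzero, and that $\beta$ converges in $L^2$.

### New results

Given a solution $u(t)$ and a primitive $\Theta_0$ of $u_0$, we transport the primitive by
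$$\Theta(t)=\Theta_0+\int_0^t(|D|u-u^2)\,d\tau.\tag{1.3}$$
The integral converges in $H^{-1}$, and $\partial_x\Theta(t)=u(t)$. In the three statements below, $\Theta_0(x)=\int_0^xu_0$.

**Theorem 1 (inverse scattering).** *The map $\mathcal S:L^2_r\to\mathcal D$ is a homeomorphism. Moreover:*

*(a) $\|u\|^2=4\pi\sum|\lambda_j|+\frac1\pi\int_0^\infty|\beta|^2$.*

*(b) For $s\ge0$, $u\in H^s$ if and only if $\lambda^s\beta\in L^2$.*

*(c) Along (BO), $\mathcal S(u(t))=\big((\lambda_j),(\gamma_j-2\lambda_jt),e^{i\Theta(t,0)}e^{it\lambda^2}\beta\big)$. The scalar factor $e^{i\Theta(t,0)}$ disappears if $\beta$ is computed with the primitive $\Theta(t)$.*

Given the data of $u_0$, define
$$Q_j(t,x)=\frac{4|\lambda_j|}{1+4\lambda_j^2(x-\gamma_j+2\lambda_jt)^2},\qquad \vartheta(\lambda)=\int_\lambda^\infty\frac{|\beta(\mu)|^2}{2\pi\mu}\,d\mu,$$
and define $w_\pm\in L^2_+$ by $\hat w_-=\beta$ and $\hat w_+=e^{-i\vartheta}\beta$.

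**Theorem 2 (soliton resolution).** *Let $u_0\in L^2_r$. For every finite $\ell\le N$,*
$$\lim_{t\to\pm\infty}\Big\|u(t)-\sum_{j\le\ell}Q_j(t)-2\operatorname{Re}\Big(e^{i\int_0^xu_0}\,e^{itD^2}w_\pm\Big)\Big\|^2=4\pi\sum_{j>\ell}|\lambda_j|.$$
*If $u_0\in H^s$ with $s>0$, the upper limit of the squared $H^s$ norm is at most $C(s,u_0)\sum_{j>\ell}|\lambda_j|$.*

The error thus tends to zero if $\ell=N<\infty$, or if $N=\infty$ and $\ell=\ell(t)\to\infty$ slowly enough.

**Corollary 3.** *(a) Both maps $u_0\mapsto((\lambda_j),(\gamma_j),\hat w_\pm)$ are homeomorphisms onto $\mathcal D$. So every asymptotic state arises from exactly one solution.*

*(b) If $\int_0^{\mp\infty}u_0$ converges, even conditionally, the radiation is asymptotically free as $t\to\pm\infty$.*

*(c) For $u_0=-\langle x\rangle^{-\alpha}$ with $\frac12<\alpha\le1$, there are no solitons, yet $u(t)$ is not asymptotic in $L^2$ to any free wave $e^{t\partial_x|D|}f$.*

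The range $-\frac12<s<0$ is not treated here.

There are two main ideas. First, we normalize the Fokas–Ablowitz equations at $\lambda=\infty$ instead of $\lambda=0$, and control the threshold $\lambda=0$ by a rank-one argument. This gives uniqueness (Section 4). Second, we push wave packets to high frequency to obtain an estimate that is uniform in time (Section 5). The factor $E$ is the one that appears in Tao's gauge transform [T].

## 2. Tools

For $u\in L^2_r$ we have $\|uf\|\le\|u\|\|f\|_\infty$, and $\Pi u(D+i)^{-1}$ is Hilbert–Schmidt. So $L$ is self-adjoint with essential spectrum $[0,\infty)$. The resolvent $R_z=(L-z)^{-1}:L^2_+\to H^1_+$ is norm continuous in $u$. For $u$ in a bounded set, we fix $\kappa\ge\|u\|^2$ such that $L+\kappa\ge1$ and $\|(L+\kappa)f\|\approx\|f\|_{H^1}$. Put
$$m_z=1+R_z\Pi u .$$
This is Wu's Jost function $m_1$.

Let $X^*$ be the operator $i\,d/d\xi$ acting on $\hat f\in H^1(0,\infty)$, and let $I_+f=\hat f(0+)$. A function $f\in L^2_+$ lies in $\operatorname{Dom}X^*$ exactly when $xf+c\in L^2$ for some constant $c$. In that case $c=I_+f/2\pi i$ and $X^*f=xf+c$. We also have $X^*\Pi F=\Pi(xF)$ if $F,xF\in L^2$, and $e^{-i\eta X^*}f=\Pi(e^{-i\eta x}f)$ for $\eta\ge0$.

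We use the following results without proof.

**(A) Well-posedness** [IK, KLV]. The flow of (BO) is continuous from $L^2_r$ to $C([-T,T];L^2_r)$ for every $T$. It conserves $\|u\|$ and preserves $H^\infty$.

**(B) Jost solutions** [W2, Theorem 3.5, Lemmas 4.1, 4.2, 4.4, Theorem 6.3]. Let $u\in C_c^\infty$ be real and $\lambda>0$. The operators $(D-\lambda\mp i\varepsilon)^{-1}\Pi:L^1\cap L^2\to L^\infty$ are bounded, uniformly in $\varepsilon>0$ and locally uniformly in $\lambda$, and have pointwise limits as $\varepsilon\to0$. The equations
$$\psi_\pm=e^{i\lambda x}+(D-\lambda\mp i0)^{-1}\Pi(u\psi_\pm)$$
have unique bounded solutions, and $m_z(x)$ has continuous boundary values on $(0,\infty)$. With $\rho(\lambda)=\int u\psi_-\,dx$,
$$\partial_\lambda(e^{-i\lambda x}\psi_-)=-\frac{e^{-i\lambda x}\rho(\lambda)}{2\pi\lambda}\,m_{\lambda-i0},\qquad\lim_{\lambda\to\infty}e^{-i\lambda x}\psi_-=e^{-i\int_x^\infty u},$$
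$$\psi_+=\exp\Big(i\int u+i\int_\lambda^\infty\frac{|\rho(\mu)|^2}{2\pi\mu}d\mu\Big)\psi_- .$$

**(C) The explicit formula** [G]; see also [GGM, Lemma 4.1]. For an $H^\infty$ solution put $L_t=L_{u(t)}$ and $T_v=\Pi v$. Solve $U'=i(T_{|D|u}-T_u^2)U$ with $U(0)=1$. Then $\Omega_t=U(t)e^{itL_0^2}$ is unitary, $L_t\Omega_t=\Omega_tL_0$, $\Omega_t\Pi u_0=\Pi u(t)$, and
$$(\Omega_tf)(z)=\tfrac1{2\pi i}I_+\big((X^*-2tL_0-z)^{-1}f\big),\qquad\operatorname{Im}z>0 .$$
Differentiating the definition of $\Omega_t$, and applying the formula to $(X^*-2tL_0-z)f$, gives
$$\partial_t\Omega_tf=i\Pi\big[(D-u)^2+(|D|u)-u^2\big]\Omega_tf\qquad(f\in H^2_+),\tag{2.1}$$
$$X^*\Omega_tf=\Omega_t(X^*-2tL_0)f\qquad(f\in H^1_+\cap\operatorname{Dom}X^*).\tag{2.2}$$

**(D) Pearson's theorem** [RS, Theorem XI.7]. Suppose $A_1,A_2$ are self-adjoint, $T$ is bounded, and $A_1T-TA_2$ is trace class. Then $\lim_{y\to\infty}e^{iyA_1}Te^{-iyA_2}f$ exists for every $f$ in the absolutely continuous subspace of $A_2$.

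**(E) Poltoratski's theorem** [P, JL]. Let $\sigma$ be a finite positive measure, $p\in L^1(\sigma)$, and $F(z)=\int\frac{d\sigma}{\lambda-z}$. For almost every $\lambda_0$ with respect to the singular part of $\sigma$, as $z=\lambda_0+i\varepsilon\to\lambda_0$,
$$|F(z)|\to\infty\qquad\text{and}\qquad \frac1{F(z)}\int\frac{p\,d\sigma}{\lambda-z}\to p(\lambda_0).$$

## 3. The direct problem in $L^2$

For $x\in\mathbb R$, let $e_x\in L^2_+$ represent the functional $f\mapsto(R_{-\kappa}f)(x)$. These vectors are uniformly bounded, depend continuously on $u$, and span a dense subspace. Let $\sigma_x$ be $(\lambda+\kappa)^2$ times the spectral measure of $e_x$.

The first lemma is a form of the commutation relation between $X^*$ and $L$ used in [S, G, BKV].

**Lemma 3.1.** *For $z\notin\sigma(L)$ and $F\in\operatorname{Dom}X^*$,*
$$xR_zF=R_zX^*F-iR_z^2F+\frac{I_+F+\langle R_zF,\Pi u\rangle}{2\pi iz}\,m_z.\tag{3.1}$$
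*Consequently, for every $x$,*
$$\int\frac{d\sigma_x(\lambda)}{(\lambda-z)^2}=-\frac{m_z(x)\overline{m_{\bar z}(x)}}{2\pi z}.\tag{3.2}$$

*Proof.* By continuity it suffices to prove (3.1) for $u\in C_c^\infty$. Let $f=R_zF$, so that $(\xi-z)\hat f=\hat F+\widehat{uf}$ for $\xi>0$. Hence $f\in\operatorname{Dom}X^*$, $X^*f\in H^1_+$, and $-zI_+f=I_+F+\langle f,\Pi u\rangle$. From $X^*Df=DX^*f+if$ and $X^*\Pi(uf)=\Pi(uxf)$ we get
$$X^*F=(L-z)X^*f+if+\tfrac{I_+f}{2\pi i}\Pi u .$$
Apply $R_z$ and use $xf=X^*f-I_+f/2\pi i$. This gives (3.1).

Now fix $x$ and take $\hat F(\xi)=e^{-ix\xi-\varepsilon\xi}$ on $\xi>0$. Then $X^*F=(x-i\varepsilon)F$, $I_+F=1$, $\|F\|\lesssim\varepsilon^{-1/2}$, and $\langle f,F\rangle=f(x+i\varepsilon)$ for $f\in L^2_+$. In particular $R_{-\kappa}F\rightharpoonup e_x$ as $\varepsilon\to0$. Evaluating (3.1) at $x$ and letting $\varepsilon\to0$ gives (3.2). ∎

Part (i) of the next proposition is essentially known [W1, GG, BKV], and (iii) is in [PT1]. Both follow quickly from the lemma.

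**Proposition 3.2.** *(i) Each $\lambda_j<0$ is simple, $\|a_j\|^2=2\pi|\lambda_j|$, and (1.1) holds. Moreover,*
$$m_z=a_j\Big[\frac1{\lambda_j-z}-i(x-\zeta_j)\Big]+O(\lambda_j-z),\qquad\zeta_j=\frac{\langle X^*a_j,a_j\rangle}{\|a_j\|^2}.\tag{3.3}$$
*(ii) $\ker L\perp\Pi u$.*

*(iii) $L$ is purely absolutely continuous on $(0,\infty)$.*

*Proof.* (i) Let $P_j$ be the spectral projection. Then $R_z^2=P_j(\lambda_j-z)^{-2}+O(1)$ and $m_z=a_j(\lambda_j-z)^{-1}+1+r_j+O(\lambda_j-z)$.

The double pole in (3.1) gives $P_jF=\langle F,a_j\rangle a_j/(2\pi|\lambda_j|)$. This proves simplicity and the formula for $\|a_j\|$. The simple pole gives $xa_j=\zeta_ja_j+i(1+r_j)$ for some $\zeta_j\in\mathbb C$, and (3.3) follows. The left side of (3.2) has no residue at $\lambda_j$, which forces $\operatorname{Im}\zeta_j=1/(2\lambda_j)$.

(ii) If $L\varphi=0$, then $\widehat{u\varphi}(\xi)/\xi=\hat\varphi(\xi)\in L^2(0,\infty)$. Since $\widehat{u\varphi}$ is continuous, it vanishes at $0$.

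(iii) By the spectral theorem, $m_z(x)=1+\int\frac{p\,d\sigma_x}{\lambda-z}$ for some $p\in L^2(\sigma_x)$. Suppose $\sigma_x$ has a singular part in an open interval $I\Subset(0,\infty)$, and put $F(z)=\int_I\frac{d\sigma_x}{\lambda-z}$. By (E) and (3.2), there is $\lambda_0\in I$ such that, along $z=\lambda_0+i\varepsilon$,
$$-1/F\to0,\qquad(-1/F)'=F'/F^2\to-\frac{|p(\lambda_0)|^2}{2\pi\lambda_0}\le0 .$$
Hence $\operatorname{Im}(-1/F)\le o(\varepsilon)$. But $\operatorname{Im}(-1/F)$ is positive and harmonic in the upper half-plane, so it is at least $c\varepsilon$ by Harnack's inequality. This contradiction shows that every $\sigma_x$ is absolutely continuous on $(0,\infty)$. ∎

*Remark.* We do not assume $\ker L=0$, because this can fail. Let $\varphi=(x+i)^{-2/3}$. The function $f=\Pi_-D|\varphi|^2$ is $O(\langle z\rangle^{-2})$ in the closed lower half-plane, so $f/\bar\varphi\in\Pi_-L^2$. Then $u=(\bar\varphi D\varphi-f)/|\varphi|^2$ is real, $u=O(\langle x\rangle^{-2/3})$, and $L_u\varphi=0$. Thus the exclusion of the eigenvalue $0$ in [BKV, Proposition 3.1] needs an extra hypothesis. Nothing below depends on this remark.

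### The wave operator

Let $\mathcal T=\{g:\hat g\in C_c^\infty(0,\infty)\}$ and $g_y=g(\cdot-y)=e^{-iyD}g$. Put $JG=\Pi(EG)$. Since $(D-u)E=ED$ as operators,
$$LJG-JDG=KG,\qquad KG:=\Pi\big(u\,\Pi_-(EG)\big),\qquad G\in H^1(\mathbb R).\tag{3.4}$$

Given $\delta>0$, take $\chi\in C_c^\infty(-\frac\delta2,\frac\delta2)$ equal to $1$ near $0$. Set
$$h=(1-\chi(D))E=\frac{1-\chi(D)}{D}(uE),\qquad\mathcal N(y)=\int\frac{u^2+|h|^2+|h'|^2}{1+(x-y)^2}\,dx .$$
Then $\|h\|_{H^1}\le C_\delta\|u\|$. The function $\mathcal N$ is bounded, integrable, and tends to $0$ at infinity. It depends continuously, in $L^1$, on $(u,\Theta(0))\in L^2_r\times\mathbb R$.

If $\operatorname{supp}\hat G\subset[\delta,\infty)$, then $(E-h)G$ has Fourier support in $[\frac\delta2,\infty)$. Therefore
$$\Pi_-(EG)=\Pi_-(hG).\tag{3.5}$$

**Lemma 3.3.** *Let $g\in\mathcal T$ with $\operatorname{supp}\hat g\subset[\delta,\infty)$, and let $G=e^{i\eta x}g_y$ with $\eta\ge0$ and $y\in\mathbb R$. Then*
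$$\|\Pi_-(EG)\|_{H^1}^2+\|KG\|\le C_g\,\mathcal N(y),$$
*where $C_g$ depends only on finitely many Schwartz seminorms of $g$.*

*Proof.* Let $f=hg_y$ and $n=\Pi_-(EG)=\Pi_-(e^{i\eta x}f)$. Since $\eta\ge0$, the operator $\Pi_-e^{i\eta x}$ is a contraction on $H^1$. Also $(x-y)n=\Pi_-(e^{i\eta x}(x-y)f)+c$ with $|c|\le\|f\|_{L^1}$. Hence
$$\|n\|_{H^1}+\|\langle x-y\rangle n\|_\infty\le C_g\,\mathcal N(y)^{1/2}.$$
Finally, $\|un\|\le\|\langle x-y\rangle^{-1}u\|\,\|\langle x-y\rangle n\|_\infty$. ∎

**Proposition 3.4.** *The limit (1.2) exists. The operator $W$ is an isometry of $L^2_+$ onto $\operatorname{Ran}1_{(0,\infty)}(L)$, and $LW=WD$. Hence*
$$\Pi u=\sum_ja_j+Ww,\qquad\|\Pi u\|^2=2\pi\sum_j|\lambda_j|+\|w\|^2.\tag{3.6}$$
*Moreover, $W$ is strongly continuous in $(u,\Theta(0))$, and $\mathcal S:L^2_r\to\mathcal D$ is continuous.*

*Proof.* We use Cook's method. By (3.4) and Lemma 3.3, for $g\in\mathcal T$,
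$$Wg=Jg+i\int_0^\infty e^{iyL}Kg_y\,dy,\qquad\|(W-J)g_y\|\le C_g\int_y^\infty\mathcal N.\tag{3.7}$$
This gives existence, intertwining and strong continuity. The operator $W$ is isometric because $\|\Pi_-(Eg_y)\|\to0$.

To find the range, regard $J$ as a map $L^2(\mathbb R)\to L^2_+$, so that $JJ^*=1$. The operator $R_zJ-J(D-z)^{-1}=-R_zK(D-z)^{-1}$ is compact. By the Stone–Weierstrass theorem, $\phi(L)J-J\phi(D)$ is compact for every $\phi\in C_0(\mathbb R)$.

Take a real $\phi\in C_c^\infty(\delta,\infty)$ and set $T=\phi(L)J\phi(D)$. By (3.5),
$$LT-TD=\big[\phi(L)\Pi u\big]\big[\Pi_-h\,\phi(D)\big],$$
a product of two Hilbert–Schmidt operators. Let $f=\phi(L)f$. By (D) and Proposition 3.2(iii), the limit $g=\lim e^{iyD}T^*e^{-iyL}f\in L^2_+$ exists.

Since $T^*-J^*\phi(L)^2$ is compact and $e^{-iyL}f\rightharpoonup0$, we get $J^*e^{-iyL}f-e^{-iyD}g\to0$. Applying $J$ gives $f=Wg$. Such $f$ are dense in $\operatorname{Ran}1_{(0,\infty)}(L)$, so this is the range of $W$. Now (3.6) follows from Proposition 3.2.

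Finally, let $u_n\to u$. Resolvent convergence gives $\lambda_j^n\to\lambda_j$ for all $j$. For $j\le N$ it also gives $a_j^n\to a_j$ and $r_j^n\to r_j$ in $H^1$, so $\gamma_j^n\to\gamma_j$ by (1.1). Strong continuity of $W$ gives $w_n\rightharpoonup w$.

In the norm identity (3.6), the left side converges and both terms on the right are lower semicontinuous. Hence both terms converge. So $(\lambda_j^n)\to(\lambda_j)$ in $\ell^1$ and $w_n\to w$ in norm. ∎

This proves Theorem 1(a).

## 4. Injectivity and properness

Fix $u$ and $x$, and put $b(\lambda)=e^{i\lambda x}\beta(\lambda)$. For $c\in\mathbb C$, a sequence $\alpha=(\alpha_j)_{j\le N}$ and a function $k$ on $(0,\infty)$, define
$$\|(\alpha,k)\|_*^2=\sum_j\frac{|\alpha_j|^2}{2\pi|\lambda_j|(\lambda_j+\kappa)^2}+\frac1{2\pi}\int_0^\infty\frac{|k|^2\,d\lambda}{(\lambda+\kappa)^2},$$
$$M(z)=c+\sum_j\frac{\alpha_j}{\lambda_j-z}+\frac1{2\pi}\int_0^\infty\frac{bk}{\lambda-z}\,d\lambda .$$
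By Cauchy–Schwarz and (3.6),
$$\sum|\alpha_j|\le\kappa\|\Pi u\|\,\|(\alpha,k)\|_*,\qquad|M(-\kappa)-c|\le\|\Pi u\|\,\|(\alpha,k)\|_*.\tag{4.1}$$

We call $(c,\alpha,k)$ a *solution* if $\|(\alpha,k)\|_*<\infty$, $k$ is locally absolutely continuous on $(0,\infty)$ with a finite limit $k(\infty)$, and
$$k'=-\frac{\bar b\,M_-}{2\pi\lambda}.\tag{4.2}$$
Here $M_\pm(\lambda)=M(\lambda\pm i0)$. These limits exist in $L^2_{\rm loc}(0,\infty)$, and $M_+-M_-=ibk$. This linear system is the differential form of the Fokas–Ablowitz equations.

**Lemma 4.1.** *Let $(c,\alpha,k)$ be a solution, let $A=|c|+\|(\alpha,k)\|_*$, and let $\delta>0$. Then*
$$\|k\|_{L^\infty(\delta,\infty)}+\|k'\|_{L^1(\delta,\infty)}+\|M_-\|_{(L^\infty+L^2)(\delta,\infty)}+\|k-k(\infty)\|_{L^2(0,\infty)}\le CA .$$
*The constant depends only on $\delta$, a bound for $\|u\|$, and a compact subset of $L^2$ containing $\beta$. In particular it is independent of $x$.*

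*Proof.* Let $\phi$ be a smooth cutoff, equal to $0$ on $(0,\frac\delta2]$ and to $1$ on $[\delta,\infty)$. Put $v=\phi k$, which is bounded. We have $|\phi(\lambda)-\phi(\mu)|\le C|\lambda-\mu|/(1+\mu)$, and therefore
$$\phi(\lambda)M_-(\lambda)=\frac1{2\pi}\int\frac{b(\mu)v(\mu)}{\mu-\lambda+i0}\,d\mu+O(A).$$
The first term has $L^2$ norm at most $\|\beta v\|$. By (4.2), for every $R$,
$$\|v\|_\infty\le\|v'\|_{L^1}\le CA+C\|\beta v\|\le C_RA+C\big\|\beta\,1_{\{|\beta|>R\}\cup\{\lambda>R\}}\big\|\,\|v\|_\infty .$$
For $R$ large, uniformly on compact sets of $\beta$, the last term can be absorbed. This proves the first three bounds.

Taking $\delta=1$ and integrating (4.2) gives $|k(\lambda)-k(\infty)|\le CA\big(\lambda^{-1}+\int_\lambda^\infty|\beta|\,\frac{d\mu}\mu\big)$ for $\lambda\ge1$. Hardy's inequality gives the last bound on $(1,\infty)$. On $(0,1)$ it follows from the definition of $A$. ∎

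Define $k(x,\lambda)=e^{-i\lambda x}(\lambda+\kappa)\overline{\widehat{W^*e_x}(\lambda)}$, so that
$$Wg(x)=\frac1{2\pi}\int_0^\infty e^{i\lambda x}k(x,\lambda)\hat g(\lambda)\,d\lambda\qquad(g\in H^1_+).\tag{4.3}$$
By Propositions 3.2 and 3.4,
$$\sigma_x=\sigma_x(\{0\})\delta_0+\sum_j\frac{|a_j(x)|^2}{2\pi|\lambda_j|}\delta_{\lambda_j}+|k(x,\lambda)|^2\frac{d\lambda}{2\pi}.\tag{4.4}$$
For the triple $(1,(a_j(x)),k(x,\cdot))$ we thus have $A\le1+\|e_x\|$ and $M(z)=m_z(x)$.

**Proposition 4.2.** *This triple is a solution, and $k(x,\infty)=E(x)$. For almost every $x$,*
$$\Pi u(x)=E(x)w(x)+\sum_ja_j(x)+\frac1{2\pi}\int_0^\infty b\,\big(k(x,\lambda)-E(x)\big)\,d\lambda.\tag{4.5}$$

*Proof.* First let $u\in C_c^\infty$ and $g\in\mathcal T$. Then $e^{iyD}e^{-iyL}Wg\to E(+\infty)g$. By Duhamel's formula and Abel summation,
$$E(+\infty)g=Wg+\lim_{\varepsilon\to0}\,i\int_0^\infty e^{-\varepsilon y}e^{iyD}\Pi\big(uWe^{-iyD}g\big)dy .$$
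Insert (4.3) and write $\psi=e^{i\lambda x}k$. By Fubini's theorem, $u\psi(\cdot,\lambda)\in L^1\cap L^2$, with norm locally square integrable in $\lambda$. Since $g$ is arbitrary, for almost every $\lambda$,
$$\psi=E(+\infty)e^{i\lambda x}+(D-\lambda+i0)^{-1}\Pi(u\psi).$$
Uniqueness in (B) gives
$$\psi=E(+\infty)\psi_-,\qquad\bar\beta=E(+\infty)\rho.\tag{4.6}$$
Now (4.2) and $k(x,\infty)=E(x)$ follow from (B).

For general $u$, take $u_n\in C_c^\infty$ with $u_n\to u$ and $\Theta_n(0)=\Theta(0)$. Then $\beta_n\to\beta$ in $L^2$, and $k_n\rightharpoonup k$ in $L^2_{\rm loc}$. By Lemma 4.1,
$$\int_I|k_n'|\le C\big(\|\beta_n/\lambda\|_{L^1(I)}+\|\beta_n/\lambda\|_{L^2(I)}\big),\qquad I\subset[\delta,\infty).$$
So the $k_n$ are bounded and equicontinuous on $[\delta,\infty]$. They converge uniformly there, and $k(x,\infty)=E(x)$.

The part of $M^n_-$ coming from the integral over $(\delta,\infty)$ converges in $L^2$. The rest of $M^n$ is holomorphic and uniformly bounded on $\operatorname{Re}z>2\delta$. It converges for nonreal $z$, because $m_z^n(x)\to m_z(x)$, and hence locally uniformly. Thus (4.2) passes to the limit.

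Finally, (4.5) follows from (3.6) and (4.3) by truncating $\beta$, since $k-E(x)\in L^2(0,\infty)$. ∎

**Proposition 4.3.** *$\mathcal S$ is injective.*

*Proof.* Suppose $\mathcal S(u^1)=\mathcal S(u^2)$. Fix $x$ and suppress it from the notation. For $p,q\in\{1,2\}$ define
$$\Phi^{pq}(z)=\frac{m^p_z\,\overline{m^q_{\bar z}}}{2\pi z}+\sum_j\frac{a^p_j\overline{a^q_j}}{2\pi|\lambda_j|(\lambda_j-z)^2}+\frac1{2\pi}\int_0^\infty\frac{k^p\overline{k^q}}{(\lambda-z)^2}\,d\lambda .$$

*Step 1: $\Phi^{pq}$ is holomorphic on $\mathbb C\setminus\{0\}$.* The two potentials have the same $\zeta_j$, and $i(\zeta_j-\bar\zeta_j)=-1/\lambda_j$. By (3.3), the principal part of the first term at $\lambda_j$ is $a_j^p\overline{a_j^q}/(2\pi\lambda_j(\lambda_j-z)^2)$. The sum cancels it.

By (4.2), the jump of the first term across $(0,\infty)$ is
$$\frac{M^p_+\overline{M^q_-}-M^p_-\overline{M^q_+}}{2\pi\lambda}=\frac{i\big(bk^p\overline{M^q_-}+\bar bM^p_-\overline{k^q}\big)}{2\pi\lambda}=-i\big(k^p\overline{k^q}\big)' .$$
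The jump of the integral is $+i(k^p\overline{k^q})'$. The distributional boundary values of $\Phi^{pq}$ therefore agree, and $\Phi^{pq}$ extends across $(0,\infty)$.

*Step 2: computing $\Phi^{pq}$.* We have $|z\Phi^{pq}|\le C(1+|z|)^3/|\operatorname{Im}z|^2$. Apply the maximum principle to $(z^2-r^2/4)^2(z^2-4r^2)^2z\Phi^{pq}$ on the annulus $r/2\le|z|\le2r$. This gives $|z\Phi^{pq}|\le C(1+|z|)^3/|z|^2$, so $\Phi^{pq}$ is a Laurent polynomial.

Now restrict $z$ to the imaginary axis and use dominated convergence. As $z\to\infty$, we have $m^p_z\to1$. Since $k^p(\infty)=E^p$, it follows that $z\Phi^{pq}\to(1-E^p\overline{E^q})/2\pi$. As $z\to0$, we have $zm_z^p\to0$, and the sum and the integral are $o(|z|^{-2})$. Hence
$$\Phi^{pq}(z)=\frac{1-E^p\overline{E^q}}{2\pi z}+\frac{c^{pq}}{z^2},\qquad c^{pq}=\lim_{i\mathbb R\ni z\to0}\frac{z\,m_z^p\,\overline{m^q_{\bar z}}}{2\pi}.$$

The matrix $(c^{pq})$ has three properties:

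- It has rank at most one, being a limit of such matrices.
- It is Hermitian, because $\overline{\Phi^{pq}(\bar z)}=\Phi^{qp}(z)$.
- Its diagonal entries are $c^{pp}=-\sigma^p_x(\{0\})\le0$, by (3.2) and (4.4).

It is therefore negative semidefinite.

*Step 3: a pointwise estimate.* Put $\alpha_j=a_j^1-a_j^2$, $k=k^1-k^2$ and $e=E^1-E^2$. Then $(0,\alpha,k)$ is a solution with $k(\infty)=e$ and $M(z)=m^1_z-m^2_z$. Evaluate $\Phi^{11}-\Phi^{12}-\Phi^{21}+\Phi^{22}$ at $z=-\kappa$. By Step 2,
$$\|(\alpha,k)\|_*^2-\frac{|M(-\kappa)|^2}{2\pi\kappa}\le\frac{|e|^2}{2\pi\kappa}.$$
By (4.1) and $\kappa\ge\|u^1\|^2$, this gives $\|(\alpha,k)\|_*\le C|e|$. Then (4.1) and Lemma 4.1 give $\sum|\alpha_j|+\|k-e\|_{L^2}\le C|e|$, with $C$ independent of $x$.

Subtracting the two identities (4.5), we obtain for almost every $x$
$$|u^1-u^2|(x)\le C(1+|w(x)|)\,|e(x)|\le C(1+|w(x)|)\,\Big|\int_0^x(u^1-u^2)\Big| .$$
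Gronwall's inequality yields $u^1=u^2$. ∎

**Proposition 4.4.** *If $\mathcal S(u_n)$ converges in $\mathcal D$, then $(u_n)$ is precompact in $L^2$.*

*Proof.* By (3.6), $(u_n)$ is bounded, and $\|\sum_{j>\ell}a_j^n\|^2=2\pi\sum_{j>\ell}|\lambda^n_j|$ is uniformly small for large $\ell$.

If $\lambda_j^n\to0$, then $a_j^n\to0$. Otherwise $\lambda_j^n$ stays away from the rest of the spectrum, so $r_j^n$ is bounded in $H^1$. Since $\zeta_j^n$ converges to a nonreal point, (1.1) shows that $(a_j^n)_n$ is precompact.

As $w_n$ converges, it remains to show that $(W_ng)_n$ is precompact for each $g\in\mathcal T$. This sequence is bounded in $H^1$. Integrating (4.3) by parts and using Lemma 4.1 gives $|xW_ng(x)|\le C_g$ for all $x$ and $n$. These two bounds imply precompactness. ∎

## 5. Time evolution and a uniform estimate

Let $u(t)$ be an $L^2$ solution, and let $\Theta_0$ be any primitive of $u_0$. A subscript $t$ refers to the pair $(u(t),\Theta(t))$ given by (1.3). Testing (1.3) against a fixed bump function shows that $\Theta(t,0)$ depends continuously on $(u_0,\Theta_0(0))$.

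**Proposition 5.1.** *The $\lambda_j$ are conserved, $\gamma_j(t)=\gamma_j-2\lambda_jt$, and $W_t^*\Pi u(t)=e^{itD^2}w$. Moreover, for $g\in\mathcal T$ and $y\in\mathbb R$,*
$$\sup_{t>0}\big\|(W_t-J_t)e^{itD^2}g_y\big\|\le C_g\int_y^\infty\mathcal N_0.\tag{5.1}$$

*Proof.* By (A) and Proposition 3.4, we may assume $u_0\in H^\infty$. By (C), the $\lambda_j$ are conserved and $a_j(t)=\Omega_ta_j$. The law for $\gamma_j$ follows from (2.2) and (3.3).

For $G\in\mathcal T$, the function $f=E_te^{itD^2}G$ solves $\partial_tf=i[(D-u)^2+(|D|u)-u^2]f$. For $n=\Pi_-n$, one has
$$\Pi\big[(D-u)^2+(|D|u)-u^2\big]n=-2\Pi(uDn),$$
because $|D|u-Du$ has only negative frequencies. Comparing $\Pi f$ with (2.1), Duhamel's formula gives
$$\|\Omega_tJ_0G-J_te^{itD^2}G\|\le2\Big|\int_0^t\|u(\tau)\|_\infty\,\|\Pi_-(E_\tau e^{i\tau D^2}G)\|_{H^1}\,d\tau\Big|.\tag{5.2}$$

Take $G=g_y$ and let $y\to\infty$. The right side tends to $0$, by Lemma 3.3 and dominated convergence. Applying $e^{iyL_t}$ gives
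$$\Omega_tW_0=W_te^{itD^2}.\tag{5.3}$$
Hence $W_t^*\Pi u(t)=W_t^*\Omega_t\Pi u_0=e^{itD^2}w$.

To prove (5.1), fix $t>0$. For $\eta\ge0$ set
$$G(\eta)=e^{-it\eta^2}e^{i\eta x}g_{y+2t\eta},\qquad F(\eta)=J_0G(\eta).$$
Then $G'=i(x-2tD)G$. By (3.4), $F'=i(X^*-2tL_0)F+2itK_0G$. By (2.2),
$$\frac{d}{d\eta}\Big[e^{-i\eta X^*}\Omega_tF(\eta)\Big]=2it\,e^{-i\eta X^*}\Omega_tK_0G(\eta).$$
By Lemma 3.3, the norm of the right side is at most $2tC_g\,\mathcal N_0(y+2t\eta)$. The integral of this bound over $\eta>0$ is $C_g\int_y^\infty\mathcal N_0$, which does not depend on $t$.

At $\eta=0$ the bracket equals $\Omega_tJ_0g_y$. To find its limit as $\eta\to\infty$, note that
$$e^{i\tau D^2}G(\eta)=e^{i(\tau-t)\eta^2}e^{i\eta x}\big(e^{i\tau D^2}g\big)_{y+2(t-\tau)\eta}.$$
For $G=G(\eta)$, the integrand in (5.2) is therefore $O(\mathcal N_\tau(y+2(t-\tau)\eta)^{1/2})$, and the integral tends to $0$. So the bracket converges to
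$$e^{-i\eta X^*}\Pi\big(E_te^{i\eta x}e^{itD^2}g_y\big)=J_te^{itD^2}g_y .$$
We have shown that $\|\Omega_tJ_0g_y-J_te^{itD^2}g_y\|\le C_g\int_y^\infty\mathcal N_0$. Together with (3.7) and (5.3), this proves (5.1). ∎

This proves Theorem 1(c).

## 6. Surjectivity

By Propositions 3.4, 4.3 and 4.4, $\mathcal S$ is a homeomorphism onto a closed subset of $\mathcal D$. It remains to approximate any given data with $N<\infty$ and $\beta=\hat w$, $w\in\mathcal T$, since such data are dense. We build a superposition of solitons and radiation at a large time $t$ and then flow backwards.

For $\theta\in\mathbb R$, put
$$z_j=\zeta_j-2\lambda_jt,\qquad q_j=\frac i{x-z_j},\qquad G=e^{i\theta}e^{itD^2}w,\qquad u=\sum_jQ_j+2\operatorname{Re}G,$$
where $Q_j=Q_j(t)=2\operatorname{Re}q_j$. We use the primitive $\Theta=\int_{-\infty}^xu$. Then
$$E=Be^{i\Psi},\qquad B=\prod_j\frac{x-\bar z_j}{x-z_j},\qquad\Psi=2\operatorname{Re}\,(iD)^{-1}G .$$
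The function $B$ is a Blaschke product, so $BL^2_+\subset L^2_+$.

All estimates below are as $t\to+\infty$, uniformly in $\theta$. By stationary and non-stationary phase, there is $c>0$ such that
$$|G|+|\Psi|\lesssim t^{-1/2}\langle x/t\rangle^{-2}\ \text{ on }\mathbb R,\qquad|G|+|\Psi|\lesssim(t+|x|)^{-3}\ \text{ for }x\ge-ct.\tag{6.1}$$

**Step 1: $WG=G+o(1)$.** We have $JG=G+o(1)$, because $\Psi\to0$ uniformly and $B\to1$ uniformly on $x\le0$. By (3.7), it suffices to show that $\int_0^\infty\|KG_y\|dy\to0$. Write $e^{i\Psi}=1+i\Psi+Z$ with $|Z|\le\Psi^2$.

The term $1$ contributes nothing, since $\Pi_-(BG_y)=0$.

The term $i\Psi$ contributes at most $\|u\|_\infty\|\Pi_-(\Psi G_y)\|$. For $\xi<0$,
$$|\widehat{\Psi G_y}(\xi)|=\frac1{2\pi}\Big|\int e^{i\mu(2t\xi-y)}\,\overline{\beta(\mu)}\,\beta(\mu+\xi)\frac{d\mu}\mu\Big|\lesssim(1+y+2t|\xi|)^{-3}.$$
So the integral of this contribution over $y>0$ is $O(t^{-1/2})$.

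For the term $Z$, let $f=BZG_y$. We have $\Pi(Q_j\Pi_-f)=(\Pi_-f)(z_j)\,q_j$, and Cauchy's formula gives $|(\Pi_-f)(z_j)|\le\|q_jf\|_{L^1}$. By (6.1), $\|\Psi^2G_y\|\lesssim t^{-1}\langle y/t\rangle^{-2}$, $\|G\|_{L^1}\lesssim t^{1/2}$ and $\|q_j\Psi^2\|_{L^1}\lesssim t^{-1}$. The total contribution is at most a constant times
$$\|G\|_\infty\int_0^\infty\|\Psi^2G_y\|\,dy+\sum_j\|G\|_{L^1}\|q_j\Psi^2\|_{L^1}\lesssim t^{-1/2}.$$

**Step 2: the data of $u$.** A direct computation gives $L_{Q_j}q_j=\lambda_jq_j$ and $\|q_j\|^2=2\pi|\lambda_j|$. By (6.1) and the separation of the solitons,
$$\|(L_u-\lambda_j)q_j\|=O(t^{-1}),\qquad\langle(L_u-\lambda_j)q_j,q_j\rangle=-\int(u-Q_j)|q_j|^2=O(t^{-3/2}).\tag{6.2}$$
So $L_u$ has eigenvalues $\lambda_j^*=\lambda_j+O(t^{-1})$ for $j\le N$.

Next, $\|\Pi u\|^2=2\pi\sum|\lambda_j|+\|w\|^2+o(1)$, and Step 1 gives $\langle W^*\Pi u,G\rangle=\|w\|^2+o(1)$. Let $\Sigma$ be the sum of the moduli of all other negative eigenvalues of $L_u$. Then (3.6) gives
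$$\|W^*\Pi u-G\|^2+2\pi\Sigma=o(1).\tag{6.3}$$

In particular, each $\lambda_j^*$ is separated from the rest of the spectrum by a fixed gap. So the component of $q_j$ orthogonal to its eigenspace is $O(t^{-1})$. With (6.2), this gives
$$\lambda_j^*=\lambda_j+O(t^{-3/2}),\qquad a_j^*=q_j+o(1).$$
The second relation holds in $L^2$, and hence in $L^\infty$ by the $H^1$ bound.

The gap also shows that $r_j^*$ is bounded in $H^1$. Move the origin to the point $-2\lambda_jt$. In this frame, $u\to Q_j(0)$ boundedly and locally uniformly, and $\Pi u-a_j^*\rightharpoonup0$. Any weak limit $r$ of $r_j^*$ therefore solves $(L_{Q_j(0)}-\lambda_j)r=0$ and is orthogonal to the corresponding eigenfunction. By simplicity, $r=0$. Thus $r_j^*(-2\lambda_jt)\to0$. Evaluating (1.1) at that point gives $\zeta_j^*=z_j+o(1)$.

**Step 3: flowing back.** Evolve $(u,\Theta)$ for time $-t$, and call the result $(u^\flat,\Theta^\flat)$. By Proposition 5.1 and (6.3), its data have the following form:

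- the first $N$ eigenvalues are the $\lambda^*_j$, and the others have total size $o(1)$;
- the first $N$ positions are $\gamma_j^*+2\lambda_j^*t=\gamma_j+o(1)$;
- the coefficient computed with $\Theta^\flat$ is $e^{i\theta}\beta+o(1)$.

Normalizing the primitive multiplies the coefficient by $e^{ic(\theta)}$, where $c(\theta)=\Theta^\flat(0)$. For fixed $t$, the real function $c$ is continuous and $2\pi$-periodic. By the intermediate value theorem we can choose $\theta$ with $\theta+c(\theta)=0$. With this choice, $\mathcal S(u^\flat)$ converges to the prescribed data as $t\to\infty$.

Hence $\mathcal S$ is a homeomorphism onto $\mathcal D$. ∎

## 7. Proof of Theorem 2 in $L^2$

We first let $t\to+\infty$. Write $q_j(t)=i/(x-\zeta_j+2\lambda_jt)$, so that $Q_j=2\operatorname{Re}q_j$. By (3.6) and Proposition 5.1,
$$\Pi u(t)=\sum_ja_j(t)+W_te^{itD^2}w.\tag{7.1}$$
We use the standard $L^2$ asymptotics
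$$e^{itD^2}f=\frac{e^{i\pi/4}e^{-ix^2/4t}}{\sqrt{4\pi t}}\,\hat f\Big(-\frac x{2t}\Big)+o(1).\tag{7.2}$$

**Step 1: the radiation.** We claim that
$$\|(W_t-E_t)e^{itD^2}f\|\to0\qquad\text{for every }f\in L^2_+.\tag{7.3}$$
By density we may take $f=g\in\mathcal T$. Let $G=e^{itD^2}g$, so that $\|G\|_{W^{1,\infty}}\lesssim t^{-1/2}$. By (3.5) and $\|h_t\|_{H^1}\lesssim\|u_0\|$, we have $\|\Pi_-(E_tG_y)\|_{H^1}+\|K_tG_y\|\lesssim t^{-1/2}$, uniformly in $y$. For fixed $Y>0$,
$$(W_t-J_t)G=i\int_0^Ye^{iyL_t}K_tG_y\,dy+e^{iYL_t}(W_t-J_t)G_Y .$$
By (5.1), $\limsup_t\|(W_t-E_t)G\|\le C_g\int_Y^\infty\mathcal N_0$. Letting $Y\to\infty$ proves (7.3).

**Step 2: the solitons.** The function
$$r_j(t)=\sum_{l\ne j}\frac{a_l(t)}{\lambda_l-\lambda_j}+W_te^{itD^2}(D-\lambda_j)^{-1}w$$
is bounded in $H^1$, uniformly in $t$. By (1.1), $a_j(t)=q_j(t)(1+r_j(t))$.

In the frame moving with $q_j(t)$, each $a_l(t)$ with $l\ne j$ therefore tends weakly to $0$. The tails of the series are uniformly small in $L^2$. The last term tends weakly to $0$ by (7.3) and dispersion. So in this frame $r_j(t)\to0$ pointwise and boundedly. By dominated convergence,
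$$\|a_j(t)-q_j(t)\|\to0.\tag{7.4}$$

We record two consequences of (7.1)–(7.4). First, since the solitons move to the right,
$$\int_{-\infty}^0\Big|\,|\Pi u(t,x)|^2-\frac{|\beta(-x/2t)|^2}{4\pi t}\Big|\,dx\to0.\tag{7.5}$$
Second,
$$\omega(\varepsilon):=\sup_{t\ge0}\|1_{[-\varepsilon,\varepsilon]}(D)u(t)\|\to0\qquad(\varepsilon\to0).\tag{7.6}$$
To see (7.6), note that bounded time intervals are handled by compactness. For large times, keep finitely many solitons, whose Fourier transforms have time-independent modulus, and approximate $w$ by $g\in\mathcal T$. Then $(E_t-h_t)e^{itD^2}g$ has no frequencies below $\delta/2$, and $\|h_te^{itD^2}g\|\to0$.

**Step 3: the phase.** We claim that
$$\Theta(t,-2t\lambda)-\Theta_0(-2t\lambda)\to-\vartheta(\lambda)\qquad\text{in }L^1_{\rm loc}(0,\infty).\tag{7.7}$$
Let $P=\chi(\sqrt tD)$, where $\chi\in C_c^\infty(-1,1)$ is real, even, and equal to $1$ near $0$. By (1.3),
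$$\Theta(t)-\Theta_0=\frac{1-P}{iD}\big(u(t)-u_0\big)+\int_0^tP|D|u\,d\tau-2\operatorname{Re}\int_0^tP\big[(\Pi u)^2\big]d\tau-P\int_0^t2|\Pi u|^2d\tau .$$
We estimate the first three terms using (7.6):

- The first has $L^2$ norm $O(\sqrt t\,\omega(\varepsilon)+1/\varepsilon)$ for every $\varepsilon>0$, hence $o(\sqrt t)$.
- The second has $L^2$ norm $O(\sqrt t\,\omega(t^{-1/2}))=o(\sqrt t)$.
- In the third, only frequencies of $\Pi u$ below $t^{-1/2}$ contribute. Its $L^1$ norm is therefore $O(t\,\omega(t^{-1/2})^2)=o(t)$.

After the substitution $x=-2t\lambda$, all three tend to $0$ in $L^1_{\rm loc}(d\lambda)$.

For the last term, the function $\lambda\mapsto\int_0^t2|\Pi u(\tau,-2t\lambda)|^2d\tau$ is bounded in $L^1(\mathbb R)$. By (7.5), it converges in $L^1(0,\infty)$ to
$$\int_0^t\frac{|\beta(t\lambda/\tau)|^2}{2\pi\tau}\,d\tau=\vartheta(\lambda).$$
In the variable $\lambda$, the operator $P$ is an approximate identity with a Schwartz kernel of width $t^{-1/2}$. This proves (7.7).

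Combining (7.2), (7.3) and (7.7), we obtain
$$\big\|W_te^{itD^2}f-E_0\,e^{itD^2}e^{-i\vartheta(D)}f\big\|\to0\qquad(f\in L^2_+).\tag{7.8}$$
By (7.1), (7.4) and (7.8), the difference in Theorem 2 equals $2\operatorname{Re}\sum_{j>\ell}a_j(t)+o(1)$. The squared norm of $2\operatorname{Re}\sum_{j>\ell}a_j(t)$ is $4\pi\sum_{j>\ell}|\lambda_j|$, as claimed.

**Step 4: negative times.** The function $u^\sharp(t,x)=u(-t,-x)$ also solves (BO). The antiunitary map $f\mapsto\overline{f(-\cdot)}$ conjugates Fourier transforms, intertwines $L_{u_0}$ with $L_{u_0^\sharp}$, and sends $E_0$ to $E_0^\sharp$. Hence $\lambda_j^\sharp=\lambda_j$, and $\gamma_j^\sharp=-\gamma_j$ by (1.1).

For $u_0\in C_c^\infty$, uniqueness in (B) gives $\psi_-^\sharp(x)=\overline{\psi_+(-x)}$. By (4.6) and the last formula in (B),
$$\beta^\sharp=E_0(-\infty)\int u_0\psi_+\,dx=e^{i\vartheta}\bar\beta .$$
By continuity, $\beta^\sharp=e^{i\vartheta}\bar\beta$ for all $u_0\in L^2_r$. So $\hat w_+^\sharp=\bar\beta$. Reflecting the result for $u^\sharp$ gives the statement for $t\to-\infty$, with $\hat w_-=\beta$. ∎

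## 8. Sobolev regularity and the corollary

Let $u\in H^r$ with $r\ge0$, and let $0\le p\le r+1$. Then $\operatorname{Dom}(L+\kappa)^p=H^p_+$ with equivalent norms, and multiplication by $E$ is bounded on $H^p$. The constants depend only on $r$, $p$ and $\|u\|_{H^r}$.

For $p\le1$ this follows by interpolation. For $p>1$ it follows by induction in steps of $\frac14$, using $D(Ef)=E(Df+uf)$ and the product estimate
$$\|uf\|_{H^{p-1}}\lesssim\|u\|_{H^r}\|f\|_{H^{p-1/4}}.$$

By (3.6),
$$\|(L+\kappa)^p\Pi u\|^2=2\pi\sum_j|\lambda_j|(\lambda_j+\kappa)^{2p}+\frac1{2\pi}\int_0^\infty(\lambda+\kappa)^{2p}|\beta|^2d\lambda .$$
Starting from $r=0$ and gaining up to one derivative at a time proves Theorem 1(b). This completes the proof of Theorem 1.

The same argument shows that $\sup_t\|u(t)\|_{H^s}<\infty$ if $u_0\in H^s$. Both operators in (7.8) are then uniformly bounded in $H^s$ and in $H^{s+1}$, and each $a_j(t)$ is bounded in $H^{s+1}$. By interpolation and density, (7.4) holds in $H^s$, and so does (7.8) for $f\in H^s_+$. Finally, $\|\sum_{j>\ell}a_j(t)\|_{H^s}^2\lesssim\sum_{j>\ell}|\lambda_j|$. This completes the proof of Theorem 2. ∎

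*Proof of Corollary 3.* (a) The function $\vartheta$ depends only on $|\beta|$, and each value $\vartheta(\lambda)$ is continuous in $\beta$. So $\beta\mapsto e^{-i\vartheta}\beta$ is a homeomorphism of $L^2(0,\infty)$. Now apply Theorem 1.

(b) By (7.2) and its reflection, $E_0$ can be replaced by the constant $E_0(\mp\infty)$ as $t\to\pm\infty$. For $f\in L^2_+$ we have $2\operatorname{Re}e^{itD^2}f=e^{t\partial_x|D|}(2\operatorname{Re}f)$, which is a free wave.

(c) Here $L\ge0$, so $N=0$ and $\beta\ne0$. Since $u_0$ is even, it suffices to consider $t\to+\infty$. Suppose $u(t)$ were asymptotic to a free wave. By Theorem 2 and (7.2), $E_0(-2t\lambda)\hat w_+(\lambda)$ would converge in $L^2$ to a limit of norm $\|\beta\|>0$.

As $x\to+\infty$, $\Theta_0(-x)$ equals $x^{1-\alpha}/(1-\alpha)$, or $\log x$ if $\alpha=1$, up to a convergent term. Hence, for each $\lambda>0$,
$$\frac1{\log T}\int_1^TE_0(-2t\lambda)\,\frac{dt}t\to0 .$$
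The limit would therefore be zero, a contradiction. ∎
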